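# Rationality of plus-pure thresholds and discreteness of jumping numbers in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the plus-pure threshold of every hypersurface in a complete regular local ring of mixed characteristic is rational. More generally, the jumping numbers of big Cohen–Macaulay test ideals along a ℚ-Cartier divisor form a discrete set of rational numbers. There is no restriction on the dimension, the prime, the ramification or the residue field.

## 1. Introduction

Let $(R,\mathfrak m)$ be a complete Noetherian local domain of mixed characteristic $(0,p)$ and dimension $n$. Let $R^+$ be its absolute integral closure, and let $0\ne f\in\mathfrak m$. For regular $R$, the *plus-pure threshold* [CPQ] is
$$\operatorname{ppt}(f)=\sup\{t\in\mathbb Q_{\ge0}: f^t\notin\mathfrak mR^+\}.$$
It is the first jumping number of the test ideals $\tau_+(R,f^t)$, and is the analogue of the log canonical and $F$-pure thresholds.

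### Previous results

In characteristic zero, jumping numbers are discrete and rational by resolution of singularities. In characteristic $p$ this is due to Blickle–Mustață–Smith [BMS], Katzman–Lyubeznik–Zhang [KLZ] and Blickle–Schwede–Takagi–Zhang [BSTZ]. Hacon–Lamarche–Schwede conjectured it in mixed characteristic [HLS, Conjecture 8.4].

Yoshikawa [Yos] proved that the perfectoid pure threshold of the single element $f=p$ in a regular ring is rational, by identifying it with an $F$-pure threshold. Thresholds of special families are computed or bounded in [CPQ], [BJP], [Yam] and [RDP], and foundations for pairs are developed in [CFM]. To my knowledge, neither rationality nor discreteness was known for general $f$, even in $\mathbb Z_p[[x]]$.

The rationality proofs in characteristic $p$ use the fact that $p$ times a jumping number is a jumping number. Benozzo, Jagathese, Pandey, Ramírez-Moreno, Schwede and Sridhar [BJP] showed that this fails for $x^3+y^3+8\in\mathbb Z_2[[x,y]]$. They identified this failure as an obstacle to proving rationality.

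### New results

A *BCM algebra* will mean a perfectoid big Cohen–Macaulay $R^+$-algebra. For $\eta\in H^n_{\mathfrak m}(R)$ put
$$\nu_f(\eta)=\inf\{t\in\mathbb Q_{\ge0}: f^t\eta=0\text{ in }H^n_{\mathfrak m}(B)\text{ for some BCM algebra }B\}.$$

**Theorem A.** *There is an integer $N\ge1$ such that $\nu_f(\eta)\in\frac1N\mathbb Z$ for all $\eta\in H^n_{\mathfrak m}(R)$.*

**Theorem B.** *Let $t$ range over $\mathbb Q_{\ge0}$.*

1. *If $R$ is regular, then $\operatorname{ppt}(f)\in\mathbb Q$. For some $N$, the ideal $\tau_+(R,f^t)$ is constant on every interval $(\frac iN,\frac{i+1}N)$.*
2. *Let $R$ be normal. Let $\Delta,D$ be effective ℚ-divisors such that $K_R+\Delta$ and $D$ are ℚ-Cartier. For some $N$, the Ma–Schwede test ideal $\tau_{\mathscr B}(R,\Delta+tD)$ of [MS] is constant on every interval $[\frac iN,\frac{i+1}N)$.*
3. *The conclusion of (2) holds for the test ideal sheaf $\tau(X,\Delta+tD)$ of [BMP], for any normal integral $X$ flat and of finite type over a complete DVR of mixed characteristic.*

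Part (1) proves the conjecture of [HLS] for complete regular local rings. Parts (2) and (3) prove its analogue for the test ideals of [MS] and [BMP], which agree with $\tau_+$ up to a small perturbation. We do not treat the unperturbed $\tau_+$ on singular rings, or non-principal ideals.

### Method

We replace local cohomology classes by Galois-equivariant functionals on ideals $I_a$. These ideals consist of perfectoid functions that vanish faster than $f^a$. Frobenius multiplies the threshold of a functional by $p$, but it is defined only on functionals killed by $p^{1/p}$.

The main new step is Theorem 4.1. It shows that a functional on $I_a$ whose threshold is close to $a$ is killed by a very small power of $p$. We can therefore alternate Frobenius and restriction indefinitely. Equivariance keeps the whole orbit in one Artinian module, and there the strategy of [BMS], [KLZ] and [BSTZ] applies.

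### Cited inputs

We use the basic stability properties of perfectoid rings [CS, §2.1], the v-topology on diamonds [Sch], and the following results.

* **(F1)** Every perfectoid ring has a $p$-completely faithfully flat, absolutely integrally closed perfectoid extension (André; [BS, Theorem 7.14]).
* **(F2)** A finite algebra $T$ over a perfectoid ring has a universal map to a perfectoid ring $T_{\rm perfd}$ [BS, Theorem 10.11].
* **(F3)** $\mathcal O^+$ is a v-sheaf, and its higher cohomology on affinoid perfectoids is almost zero [Sch, 8.7, 8.8].
* **(F4)** Reduced excellent Noetherian ℚ-schemes have projective log resolutions [Tem].
* **(F5)** Let $\Psi$ be a Frobenius-semilinear endomorphism of an Artinian module over $\kappa[[x_1,\dots,x_r]]$, where $\kappa$ is a field of characteristic $p$. If each element is killed by some power of $\Psi$, then $\Psi$ is nilpotent (Hartshorne–Speiser–Lyubeznik; [Lyu, Proposition 4.4]).
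* **(F6)** The completion of $R^+$ is a BCM algebra [Bha]. Any finite set of BCM algebras maps to a common one [MS, §4].

The proofs of Theorem B(1) and B(3) use further cited results, stated there.

## 2. Ideals defined by vanishing

In this section perfectoid rings are $p$-torsion-free. For such a ring $B$, write $\operatorname{Spa}B$ for its adic generic fibre. Inequalities between absolute values are meant at all rank one points. A function vanishing at all these points is zero, and a function with $|h|\le|p|^\epsilon$ for some $\epsilon>0$ lies in $B$.

Fix $f,g\in B$ with $|g|\le|pf|$, and let $U=\{g\ne0\}$. For real $t,s\ge0$ set
$$I_{t,s}(B)=\{h\in B: |h|\le|f|^{t'}|g|^{s'}\text{ for some }t'>t,\ s'>s\},\qquad I_t=I_{t,0}.$$
These ideals form a v-sheaf $\mathcal I_{t,s}\subset\mathcal O^+$. Note that $I_t=\bigcup_{t'>t}I_{t'}$, and that $I_0$ does not depend on $f$. The sheaves are concrete versions of the extensions by zero used in [BMP].

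The first lemma is a simple form of perfectoid Riemann extension.

**Lemma 2.1.** *If $u\in\mathcal O(U)$ and $|u|\le|g|^\epsilon$ for some $\epsilon>0$, then $u$ extends by zero to an element of $B$.*

*Proof.* Modulo $p^k$, the function $u$ vanishes on $U\cap\{|g|\le|p|^m\}$ for large $m$. It therefore glues with zero to a section of $\mathcal O^+/p^k$. By (F3), $\mathcal O^+=\varprojlim\mathcal O^+/p^k$. The resulting function is bounded by $|p|^\epsilon$, so it lies in $B$. ∎

Call $B$ *rooted* if $f$ and $g$ have compatible $p$-power roots in $B$. In that case
$$I_{t,s}(B)=\bigcup f^{t'}g^{s'}B\ \cong\ \varinjlim B. \tag{2.1}$$
Here $t'>t$ and $s'>s$ run over $\mathbb Z[1/p]$, and the transition maps are multiplication by $f^{t'-t''}g^{s'-s''}$. The equality follows from Lemma 2.1. The isomorphism holds because $f^{t'}g^{s'}b=0$ implies $g^\epsilon b=0$.

**Proposition 2.2.** *For any $B$, rooted or not:*

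1. *$H^i_v(\operatorname{Spa}B,\mathcal I_{t,s})=0$ for $i>0$.*
2. *For a map $B\to B_1$ of perfectoid rings, $(I_{t,s}(B)/p^k)\otimes_BB_1\cong I_{t,s}(B_1)/p^k$.*
3. *Multiplication by $f$ is a bijection $I_t(B)\to I_{t+1}(B)$.*
4. *If $\pi\in B$ and $\pi^p$ is a unit multiple of $p$, then $h\mapsto h^p$ is an additive bijection $I_t(B)/\pi\to I_{pt}(B)/p$.*

*Proof.* For rooted $B$, (2) and (4) follow from (2.1). So does (1): a cofinal system of transition maps is divisible by positive powers of $p$, and these kill the almost zero groups of (F3).

In general, take a rooted, $p$-completely faithfully flat cover $B\to B'$, which exists by (F1). Let $B^\bullet$ be its completed Čech nerve. The complex $I_{t,s}(B^\bullet)$ computes the cohomology in (1).

Modulo $p^k$ this complex is a descent datum. Faithfully flat descent shows that it is exact in positive degrees, and that its $H^0$ base changes to $I_{t,s}(B')/p^k$. These $H^0$ have surjective transition maps as $k$ varies. Hence the termwise $p$-completion $\widehat I_{t,s}(B^\bullet)$ is exact in positive degrees.

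For $t'>t''$ and $s'>s''$, the inclusion $I_{t',s'}(B^i)\subset I_{t'',s''}(B^i)$ factors through a copy of the $p$-complete module $B^i$, by (2.1). Thus
$$I_{t,s}(B^\bullet)=\varinjlim_{t'>t,\ s'>s}\widehat I_{t',s'}(B^\bullet).$$
This proves (1), and it proves (2) for every such cover $B\to B'$. The general case of (2) can be checked after passing to $B'\widehat\otimes_BB_1$.

The map in (4) is an isomorphism of sheaves by the rooted case, so it is bijective on sections by (1). For (3), apply Lemma 2.1 to $h/f$. Injectivity holds because elements of $I_t$ vanish off $U$. ∎

Put $\mathcal F_{t,s}=\mathcal I_{t,s}/p$. Below, $Z$ and $Z'$ are quasi-compact quasi-separated diamonds over $\mathbb Q_p$, and $f,g\in\mathcal O^+(Z)$ satisfy $|g|\le|pf|$.

**Lemma 2.3.**

1. *If $Z'\to Z$ is an isomorphism over $U$, then $R\Gamma(Z,\mathcal F_{t,s})\cong R\Gamma(Z',\mathcal F_{t,s})$.*
2. *Let a profinite group $\Pi$ act continuously on $B$, fixing $f$ and $g$. Then $I_{t,s}(B)/p$ is a discrete $\Pi$-module. If $\operatorname{Spa}B\to Z$ is an invariant v-cover that is a $\Pi$-torsor over $U$, then*
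$$R\Gamma(Z,\mathcal F_{t,s})=R\Gamma(\Pi,I_{t,s}(B)/p).$$

*Proof.* (1) By descent we may assume that $Z$ is rooted affinoid perfectoid. Consider the cone of
$$R\Gamma(Z,\mathcal O^+/p)\to R\Gamma(Z',\mathcal O^+/p).$$
By Mayer–Vietoris it is unchanged if we replace $Z$ by $\{|g|\le|p|^m\}$, for any $m$. Its cohomology is therefore killed by every $g^\epsilon$, and it vanishes in the colimit (2.1).

(2) Proposition 2.2(2) identifies $I_{t,s}(C(\Pi^i,B))/p$ with the locally constant functions $\Pi^i\to I_{t,s}(B)/p$. Applying this to orbit maps gives discreteness. By (1), we may replace the Čech nerve of the cover by $\operatorname{Spa}B\times\Pi^\bullet$. This gives the continuous cochain complex. ∎

## 3. The tower and two finiteness lemmas

The following notation holds in §§3–5.

Let $\kappa$ be algebraically closed of characteristic $p$, let $W=W(\kappa)$, and let $A=W[[x_1,\dots,x_r]]$. Let $S$ be a finite torsion-free $A$-algebra. Fix $f\in S$ and $0\ne g\in pA$ such that $g\in pfS$ and $S[1/g]$ is étale over $A$.

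Let $O$ be the completion of $W[\mu_{p^\infty}]$, and let $K=O[1/p]$. For positive $\delta\in\mathbb Z[1/p]$, write $p^\delta$ for an element of $O$ of valuation $\delta$. Put
$$\pi=p^{1/p},\qquad \varpi=\zeta_{p^4}-1,\qquad\text{so that }\varpi^3\mid\pi.$$

The rings $A_m=A[\zeta_{p^m},(1+x_1)^{1/p^m},\dots,(1+x_r)^{1/p^m}]$ are regular local. Their $p$-completed union $A_\infty$ is perfectoid, and carries an action of
$$\Gamma=\Gamma_0\rtimes\mathbb Z_p^\times,\qquad \Gamma_0=\mathbb Z_p(1)^r.$$

Let $P$ be $(S\otimes_AA_\infty)_{\rm perfd}$ modulo its $p$-power torsion, and write $I_{t,s}=I_{t,s}(P)$. By the universal property, $\Gamma$ acts continuously on $P$, and $\operatorname{Spa}P$ is a $\Gamma_0$-torsor over $(\operatorname{Spa}S)_K$. Here $S$ has the $p$-adic topology, and the subscript denotes base change of diamonds from $W[1/p]$ to $K$.

Over $U$, the map $\operatorname{Spa}P\to\operatorname{Spa}A_\infty$ is finite étale. By Lemma 2.1, its trace extends to an $A_\infty$-linear, $\Gamma$-equivariant map
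$$\operatorname{Tr}:I_0\to A_\infty.$$
Let $\mathfrak g=\{c\in A_\infty:|c|\le|g|^\epsilon\text{ for some }\epsilon>0\}$. The next lemma is a form of almost purity.

**Lemma 3.1.** *Let $k\ge1$.*

1. *$I_t=\mathfrak gI_t+p^kI_t$.*
2. *For $c\in\mathfrak g$ there are finitely many $u_i\in P$ and $v_i\in I_0$ such that, for all $h\in P$,*
$$ch\equiv\sum u_i\operatorname{Tr}(v_ih)\pmod{p^kP}.$$
3. *If $t>a\ge0$ and $s>0$, there are finitely many $h_i\in I_a$ with $I_{t,s}\subset\sum A_\infty h_i+pI_a$.*

*Proof.* (1) Check this on a rooted faithfully flat cover $B'$ of $P$. By Proposition 2.2(2) for the pair $(1,g)$, the ideal $\mathfrak gB'+p^kB'$ contains every $g^\epsilon$. Now use (2.1).

(2) Let $e$ be the idempotent of the diagonal in $\operatorname{Spa}P\times_{\operatorname{Spa}A_\infty}\operatorname{Spa}P$, defined over $U$. By Lemma 2.1, $ce$ extends to a section of $\mathcal I_0$. Proposition 2.2(2) gives
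$$ce\equiv\sum u_i\otimes v_i\pmod{p^{k+1}},\qquad v_i\in I_0.$$
Multiply by $1\otimes h$ and take the trace in the second factor. The function $ch-\sum u_i\operatorname{Tr}(v_ih)$ is bounded by $|p|^{k+1}$ on $U$ and vanishes off $U$. Hence it lies in $p^kP$.

(3) After base change to $B'$, the image of $I_{t,s}$ in $I_a/p$ lies in a cyclic submodule, by (2.1). By faithful flatness the image itself lies in a finitely generated $P$-submodule.

By (1), we may enlarge this submodule so that its generators have the form $ch$, with $c\in\mathfrak g$ and $h\in I_a$. By (2), $Pch\subset\sum A_\infty u_ih+pI_a$. ∎

Let $E=H^{r+1}_{(p,x)}(A)$, and put $E_m=A_m\otimes_AE$ for $m\le\infty$. Then
$$E_\infty=\bigoplus_{\mathbf c,\mathbf j}(1+x)^{\mathbf c}x^{-\mathbf j}\,K/O,\qquad \mathbf c\in(\mathbb Z[1/p]\cap[0,1))^r,\quad \mathbf j\in\mathbb Z_{>0}^r. \tag{3.1}$$
The group $\Gamma$ preserves each summand. The next lemma is a decompletion statement in the style of Tate and Sen.

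**Lemma 3.2.** *For every open subgroup $\Gamma'\subset\Gamma$ there is a finite $m$ with $\varpi E_\infty^{\Gamma'}\subset E_m$.*

*Proof.* Choose $j\ge2$ such that $\Gamma'$ contains $p^j\Gamma_0$ and $H=1+p^j\mathbb Z_p$. We show that $m=j+4$ works.

Suppose some coordinate of $\mathbf c$ has denominator at least $p^{j+4}$. Then an element of $p^j\Gamma_0$ acts on the corresponding summands by a root of unity of order at least $p^4$. So $\varpi$ kills their invariants. It remains to treat $(K/O)^H$.

Write $O_i=W[\zeta_{p^i}]$, and let $X_i$ be the $W$-span of the primitive $p^i$-th roots of unity. There is an $H$-stable decomposition
$$\bigcup_iO_i=O_j\oplus\bigoplus_{i>j}X_i.$$
The $H$-orbit of a primitive $p^i$-th root $\zeta$ is $\zeta\mu_{p^{i-j}}$. Therefore
$$\sum_{\sigma\in H}(\sigma-1)X_i=(\zeta_{p^{i-j}}-1)X_i.$$

The pairing $(y,z)\mapsto p^{j-i}\operatorname{Tr}_{O_i/O_j}(yz)$ on $X_i$ is $H$-invariant. It is perfect over $O_j$: the basis $\zeta^l$, for $0<l<p^{i-j}$ and $p\nmid l$, has dual basis $\zeta^{-l}$. So an invariant element of $X_i[1/p]/X_i$ is killed by $\zeta_{p^{i-j}}-1$. This divides $\varpi$ when $i\ge j+4$. ∎

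## 4. Uniform continuity in the exponent

Call a triple $(a,t,s)$ *$N$-small* if
$$a\in\tfrac1N\mathbb Z_{\ge0},\qquad t\ge a,\qquad s\ge0,\qquad t-a+Ns<\tfrac1N.$$
"For sufficiently divisible $N$" means for all multiples of some positive integer.

**Theorem 4.1.** *Fix $\delta>0$. For sufficiently divisible $N$ and every $N$-small triple, $p^\delta$ kills the cokernel of the map of coinvariants*
$$(I_{t,s}/p)_{\Gamma_0}\longrightarrow(I_a/p)_{\Gamma_0}.$$

*Proof.* **Step 1: resolve the generic fibre.** Separate the irreducible components of $\operatorname{Spec}S$, apply (F4) after inverting $p$, and extend the blow-up over $S$. This gives a projective map $\mathcal X\to\operatorname{Spec}S$ that is an isomorphism over $g\ne0$. The scheme $\mathcal X[1/p]$ is regular, and $g$ cuts out a divisor with simple normal crossings support on it. We assume nothing about the special fibre.

Let $Y$ be the adic generic fibre of the $p$-adic completion of $\mathcal X$. It is quasi-compact and quasi-separated. By properness, $Y\to\operatorname{Spa}S$ is an isomorphism over $U$. Lemma 2.3 gives
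$$H^r(Y_K,\mathcal F_{t,s})=H^r(\Gamma_0,I_{t,s}/p)=(I_{t,s}/p)_{\Gamma_0}.$$

Let $\mathcal C$ be the cone of $\mathcal F_{t,s}\to\mathcal F_{a,0}$. It suffices to prove the following for every quasi-compact open $Z\subset Y$ and every $j$.

> $(*_j)$ For each $\delta>0$, for sufficiently divisible $N$ and all $N$-small triples, $p^\delta H^j(Z_K,\mathcal C)=0$.

**Step 2: product charts.** Call $Z$ a *chart* if $Z\cong Z_1\times\mathbb D^m$, with $Z_1$ affinoid and $\mathbb D^m$ the closed unit polydisc, and if, up to units of $\mathcal O^+(Z)$,
$$f=uz^\alpha,\qquad g=wz^\beta,\qquad u,w\in\mathcal O(Z_1)^\times,\quad \alpha_i\ge0,\quad \beta_i>0.$$
We allow $m=0$. We claim that the charts form a basis of $Y$. This is a version of Kiehl's tubular neighbourhood theorem. We prove it because $Y$ need not be of finite type over $W[1/p]$.

Let $\widetilde\Omega$ be the quotient of $\Omega_{\mathcal X[1/p]/W}$ by the relations $db=\sum(\partial b/\partial x_i)dx_i$ for $b\in A$. It is coherent of generic rank $r$. A closed point $\mathfrak n$ of $\mathcal X[1/p]$ has residue field finite over $W[1/p]$. So the fibre of $\widetilde\Omega$ there is $\mathfrak n/\mathfrak n^2$, which has dimension $r$.

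Thus a regular system of parameters $y_1,\dots,y_r$ gives a local basis $dy_i$. The dual derivations $\partial_i$ commute, since their brackets factor through $\widetilde\Omega$ and kill every $y_i$.

Now take $y\in Y$. Choose such coordinates near its support, with $y_1,\dots,y_m$ defining the components of $V(g)$ through that support. The $\partial_i$ have bounded denominators on a finitely generated $A$-algebra. So they extend continuously to every small enough rational neighbourhood $\operatorname{Spa}T$ of $y$, where $T$ is a $p$-complete ring of definition. We may assume that $f$ and $g$ are monomials in $y_1,\dots,y_m$ times units of $T[1/p]$.

Choose $c$ with $p^c\partial_iT\subset T$. For $L\ge c+2$ and $i\le m$, put $z_i=y_i/p^L$ and $\theta_i=p^L\partial_i$. Let $T'$ be the completion of $T[z]$. It defines the neighbourhood $\{|y_i|\le|p|^L\text{ for }i\le m\}$ of $y$. We have
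$$\theta_i(z_l)=\delta_{il},\qquad (\theta^{\mathbf k}/\mathbf k!)\,T\subset p^{(L-c-1)|\mathbf k|}T.$$
Hence the operators $\theta^{\mathbf k}/\mathbf k!$ preserve $T'$ and tend to zero on each element.

The map $\rho(h)=\sum(-z)^{\mathbf k}\theta^{\mathbf k}h/\mathbf k!$ is a ring retraction of $T'$ onto $T_1=\bigcap\ker\theta_i$. Taylor's formula
$$h=\sum z^{\mathbf k}\rho(\theta^{\mathbf k}h/\mathbf k!)$$
gives $T'=T_1\langle z\rangle$. For a fixed unit $v$ of $T[1/p]$ and large $L$, the estimate above gives $\rho(v)/v\in1+pT'$. So $\operatorname{Spa}T'$ is a chart for large $L$.

**Step 3: $(*_j)$ holds for charts.** We use the toric computation familiar from the work of Faltings and Scholze. The sheaves depend only on $|f|$ and $|g|$, so we may take $f=uz^\alpha$ and $g=wz^\beta$.

Choose $L$ with $|p|^L\le|u|,|w|\le1$. Choose $e$ with $(\zeta_{p^e}-1)\mid p^\delta$. Take $N$ larger than $L/\delta$ and every $\beta_i$, and divisible by $p^e$ and every nonzero $p^e\alpha_i$.

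Let $\operatorname{Spa}B\to(Z_1)_K$ be affinoid perfectoid, with compatible $p$-power roots of $u$ and $w$ in $B$. Put
$$\widetilde B=B\langle z^{1/p^\infty}\rangle,\qquad \mathfrak b_{t,s}=\bigcup_{t'>t,\ s'>s}u^{t'}w^{s'}B.$$
By Lemma 2.3(2), the cohomology of $\mathcal F_{t,s}$ on $\operatorname{Spa}B\times\mathbb D^m$ is the $\mathbb Z_p(1)^m$-cohomology of $I_{t,s}(\widetilde B)/p$. By (2.1),
$$I_{t,s}(\widetilde B)/p=\bigoplus_{\substack{\mathbf c\in\mathbb Z[1/p]^m\\ c_i>t\alpha_i+s\beta_i\ \forall i}}z^{\mathbf c}\,(\mathfrak b_{t,s}/p).$$
Compare this with the same formula for $(a,0)$. There are two kinds of summand.

* *The index $\mathbf c$ occurs in both.* Since $L(t-a+s)<\delta$, we have $p^\delta\mathfrak b_{a,0}\subset\mathfrak b_{t,s}\subset\mathfrak b_{a,0}$. The map on this summand has an equivariant inverse up to $p^\delta$. So $p^\delta$ kills its kernel and cokernel on cohomology.

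* *The index occurs only for $(a,0)$.* Then $a\alpha_i<c_i\le t\alpha_i+s\beta_i$ for some $i$. If $\alpha_i>0$, this gives $a<c_i/\alpha_i<a+1/N$. If $\alpha_i=0$, it gives $0<c_i<1/N$. In either case $c_i\notin p^{-e}\mathbb Z$. The $i$-th generator of the group therefore acts by a root of unity $\zeta$ of order greater than $p^e$. The cohomology of the summand is killed by $\zeta-1$, hence by $p^\delta$.

Such $\operatorname{Spa}B$ form a basis of the v-site of $(Z_1)_K$. So the derived pushforward of $\mathcal C$ to $(Z_1)_K$ has cohomology sheaves killed by $p^{2\delta}$, in degrees at least $-1$. By the Leray spectral sequence, $p^{2(j+2)\delta}$ kills $H^j(Z_K,\mathcal C)$ for $j\ge-1$. As $\delta$ was arbitrary, $(*_j)$ follows.

**Step 4: gluing.** We prove $(*_j)$ for all $Z$ by induction on $j$. It is trivial for $j<-1$.

Cover $Z$ by finitely many charts. The Čech spectral sequence gives a finite filtration of $H^j(Z_K,\mathcal C)$. Its pieces are subquotients of the $H^j$ of the charts and of lower cohomology groups of their intersections. Step 3 handles the former, and induction handles the latter. ∎

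**Corollary 4.2.** *The following holds for sufficiently divisible $N$. Let $(a,t,s)$ be $N$-small. Let $\ell:I_a\to E_\infty$ be $A_\infty$-linear, $\Gamma_0$-equivariant and killed by a power of $p$. If $\ell(I_{t,s})=0$, then $\varpi\ell=0$.*

*Proof.* Let $Q=(I_a/I_{t,s})_{\Gamma_0}$. Theorem 4.1 gives $\varpi Q\subset pQ=(p/\varpi)\varpi Q$. Iterating, $\varpi Q\subset p^kQ$ for every $k$.

Let $\operatorname{pr}$ be the projection of (3.1) onto the part with $\mathbf c=0$. Then $\operatorname{pr}\circ\ell$ factors through $Q$, so $\operatorname{pr}(\varpi\ell(I_a))=0$. The elements $(1+x)^{\mathbf c}$ are units, so $\ker(\operatorname{pr})$ contains no nonzero $A_\infty$-submodule. ∎

## 5. Iterating Frobenius

For an $A_\infty$-linear map $\ell:I_a\to E_\infty$, define its *threshold*
$$\nu(\ell)=\inf\{t\ge a:\ell(I_t)=0\}\in[a,\infty].$$
A finite infimum is attained. In particular, $\nu(\ell)=a$ if and only if $\ell=0$. For $a'\ge a$, the restriction of $\ell$ to $I_{a'}$ has threshold $\max(a',\nu(\ell))$.

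Each $\eta=\sum s_i\otimes e_i\in S\otimes_AE$ defines a $\Gamma$-equivariant functional
$$\ell_\eta:I_0\to E_\infty,\qquad \ell_\eta(h)=\sum\operatorname{Tr}(hs_i)\otimes e_i.$$

**Theorem 5.1.** *The finite values of $\nu(\ell_\eta)$, for $\eta\in S\otimes_AE$, are rational numbers with a common denominator.*

*Proof.* Fix $N$ such that Corollary 4.2 holds for all multiples of $N$. Let $\Gamma_1=\Gamma_0\rtimes(1+p^4\mathbb Z_p)$. This group fixes $\Lambda=A[\zeta_{p^4}]$. For $a\in\frac1N\mathbb Z_{\ge0}$ define $\Lambda$-modules
$$\mathcal E_a=\operatorname{Hom}_{A_\infty}(I_a,E_\infty[p])^{\Gamma_1},\qquad M_a=\{\ell\in\varpi^2\mathcal E_a:\nu(\ell)<a+\tfrac1N\}.$$
By Corollary 4.2,
$$\varpi M_a=0. \tag{5.1}$$

Let $\Theta_N$ be the set of finite thresholds of elements of the modules $\varpi^2\mathcal E_a$. By restriction, $\Theta_N=\bigcup_a\nu(M_a)$. Clearly $\Theta_N\subset\Theta_{N'}$ when $N\mid N'$.

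By Proposition 2.2(3), precomposition with $f$ identifies $M_{a+1}$ with $M_a$ and lowers thresholds by $1$. So $\Theta_N$ is periodic. Let $\Sigma$ be its image in $\mathbb R/\mathbb Z$.

**Step 1: each finite $\nu(\ell_\eta)$ lies in $\Theta_N$.** Put $a=\lfloor N\nu(\ell_\eta)\rfloor/N$ and $\ell=\ell_\eta|_{I_a}$. Corollary 4.2 gives $\varpi\ell=0$.

Since $E$ is $p$-divisible, we can write $\eta=p\eta'$. The functional $\ell'=(p/\varpi^2)\ell_{\eta'}|_{I_a}$ is $\Gamma_1$-equivariant and satisfies $\varpi^2\ell'=\ell$. It is killed by $\varpi^3$, hence by $p$. So $\ell\in\varpi^2\mathcal E_a$.

**Step 2: $\varpi^2\mathcal E_a$ is an Artinian $\Lambda$-module.** Choose an $N$-small triple $(a,t,s)$ with $t>a$ and $s>0$. Take $h_1,\dots,h_q\in I_a$ as in Lemma 3.1(3). By Lemma 2.3(2), an open subgroup $\Gamma'\subset\Gamma_1$ fixes them modulo $pI_a$.

Thus $\ell(h_i)\in E_\infty^{\Gamma'}$ for every $\ell\in\mathcal E_a$. Lemma 3.2 gives a $\Lambda$-linear map
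$$\mathcal E_a\to E_m^{\oplus q},\qquad \ell\mapsto(\varpi\ell(h_i))_i,$$
whose target is Artinian. If $\ell$ is in the kernel, then $\varpi\ell$ vanishes on $I_{t,s}$. By Corollary 4.2, $\varpi^2\ell=0$. Hence $\varpi^2\mathcal E_a$ is a subquotient of $E_m^{\oplus q}$.

**Step 3: $p\Theta_N\subset\Theta_N$.** Frobenius $A_\infty/\pi\cong A_\infty/p$ induces a bijection
$$F:E_\infty[\pi]\to E_\infty[p],\qquad \Big[\frac b{\pi x^{\mathbf j}}\Big]\mapsto\Big[\frac{b^p}{\pi^px^{p\mathbf j}}\Big].$$
It is additive, Frobenius-semilinear and $\Gamma$-equivariant.

Suppose $\ell\in\mathcal E_a$ and $\pi\ell=0$. By Proposition 2.2(4), the rule
$$(\Phi\ell)(h^p)=F(\ell(h))$$
defines an element $\Phi\ell\in\mathcal E_{pa}$. The operator $\Phi$ is additive, and $\Phi(c\ell)=c^p\Phi\ell$ for $c\in\Lambda$. The same proposition gives $(\Phi\ell)(I_{pt})=F(\ell(I_t))$ for $t\ge a$. Therefore
$$\nu(\Phi\ell)=p\,\nu(\ell).$$

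Now let $\ell=\varpi^2\ell'\in M_a$, with $\ell'\in\mathcal E_a$. By (5.1), $\varpi^3\ell'=0$, so $\Phi\ell'$ is defined. Hence $\Phi\ell=\varpi^{2p}\Phi\ell'$ lies in $\varpi^2\mathcal E_{pa}$, and $p\nu(\ell)\in\Theta_N$.

**Step 4: $\Sigma$ does not accumulate at any point from the right.** Otherwise some $\nu(M_a)$ would contain a strictly decreasing sequence $t_i$. The submodules $\{\ell\in M_a:\nu(\ell)\le t_i\}$ would then decrease strictly, contradicting Step 2.

**Step 5: $\Sigma$ has no rational accumulation point.** Let $M=\bigoplus_{0\le a<1}M_a$. It is an Artinian module over $\Lambda/\varpi=\kappa[[x]]$.

For $\ell\in M_a$, restrict $\Phi\ell$ to $I_{a'}$, where $a'=pa+(p-1)/N$. The restriction lies in $M_{a'}$, because $p\nu(\ell)<a'+1/N$. Shift it back into $M$ by a power of $f$. This defines a Frobenius-semilinear endomorphism $\Psi$ of $M$.

For $\ell\in M_a$ put $d(\ell)=a+\frac1N-\nu(\ell)\in(0,\frac1N]$. Then
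$$d(\Psi\ell)=\min\big(\tfrac1N,\ p\,d(\ell)\big),\qquad \ell=0\iff d(\ell)=\tfrac1N.$$
So every element of $M$ is killed by a power of $\Psi$. By (F5), $\Psi^e=0$ for some $e$. Hence $d(\ell)\ge1/(Np^e)$ for all $a$ and all $\ell\in M_a$.

Thus $\Theta_N$ does not accumulate from the left at any point of $\frac1N\mathbb Z$. The same argument applies to every multiple $N'$ of $N$, and $\Theta_N\subset\Theta_{N'}$. Together with Step 4, this excludes every rational point.

**Step 6: conclusion.** The set $\Sigma'$ of accumulation points of $\Sigma$ is compact. It is stable under multiplication by $p$, by Step 3. It is countable, because by Step 4 each of its points has an interval on its right that misses $\Sigma$.

Suppose $\Sigma'\ne\varnothing$. Choose a minimal nonempty closed subset of $\Sigma'$ stable under multiplication by $p$. By Baire's theorem this subset has an isolated point $\theta$. By minimality the forward orbit of $p\theta$ is dense in it, so that orbit contains $\theta$. Then $\theta$ is periodic, hence rational. This contradicts Step 5.

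So $\Sigma$ is finite. Since it is stable under multiplication by $p$, it consists of rational points. Step 1 finishes the proof. ∎

## 6. Proofs of Theorems A and B

Return to $(R,\mathfrak m)$ and $f$. Choose a finite inclusion $A_0=C[[x_1,\dots,x_r]]\subset R$, with $C$ a Cohen ring and $r=n-1$. Choose $0\ne g\in p(fR\cap A_0)$ such that $R[1/g]$ is étale over $A_0$.

We replace BCM algebras by their $\mathfrak m$-adic completions, which does not change $H^n_{\mathfrak m}$. Let $\widehat{R^+}$ be the $\mathfrak m$-adic completion of $R^+$.

Inside $R^+$, choose an integral extension of $C$ that is a DVR with uniformizer $p$ and algebraically closed residue field $\kappa$. Its completion is $W=W(\kappa)$. This gives maps $A_0\to A=W[[x]]\to\widehat{R^+}$, and we extend the second to $A_\infty$. Sections 3–5 apply to $S=R\otimes_{A_0}A$. Each $\eta\in H^n_{\mathfrak m}(R)$ maps to $S\otimes_AE$ and so defines $\ell_\eta$.

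The following comparison is a variant of [CLM, Lemma 5.1.6].

**Proposition 6.1.** *For $t\in\mathbb Q_{\ge0}$, the following are equivalent.*

* *(a) $\ell_\eta(I_t)=0$.*
* *(b) $g^\epsilon f^t\eta=0$ in $H^n_{\mathfrak m}(R^+)$ for all rational $\epsilon>0$.*
* *(c) $f^t\eta=0$ in $H^n_{\mathfrak m}(B)$ for some BCM algebra $B$.*

*Proof.* (a)⇒(b). Lemma 3.1(2), with $k$ large, gives $\mathfrak gI_t\eta=0$ in $P\otimes_AE$. Lemma 3.1(1) then gives $I_t\eta=0$. Map $P$ to $\widehat{R^+}$. By Proposition 2.2(2), $I_t(\widehat{R^+})$ kills $\eta$, and this ideal contains $g^\epsilon f^t$.

(b)⇒(c). We use Gabber's construction. Let $B$ be the $\mathfrak m$-adic completion of
$$\Big(\prod_{i\ge0}\widehat{R^+}\Big)[\mathbf g^{-1}],\qquad \mathbf g=(g^{1/p^i})_i.$$
It is perfectoid, and $(p,x)$ is a weakly regular sequence on it. A real valuation on $R^+$ that is positive on $\mathfrak m$ shows that, for each $j$, we have $g^{j/p^i}\notin\mathfrak mR^+$ for large $i$. So $B\ne\mathfrak mB$, and $B$ is a BCM algebra.

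Write $\eta=[z/(px_1\cdots x_r)^k]$. By (b) and (F6), $g^{1/p^i}f^tz\in(p^k,x_1^k,\dots,x_r^k)\widehat{R^+}$ for all $i$. Hence $f^t\eta=0$ in $H^n_{\mathfrak m}(B)$.

(c)⇒(a). Let $\sigma_1,\dots,\sigma_d$ be automorphisms of $R^+$ extending the distinct $A_0$-embeddings of $R$. Apply (F6) to the twists of $B$ by the $\sigma_j^{-1}$. We get a BCM algebra $B'$ in which $\sigma_j(f)^t\sigma_j(\eta)=0$ for every $j$.

Each $\sigma_j|_R$ induces an $A_\infty$-algebra map $\sigma_j:P\to\widehat{R^+}$. On $I_0$ we have $\operatorname{Tr}=\sum\sigma_j$, as one checks at points. For $h\in I_t$, (2.1) gives $\sigma_j(h)\in\sigma_j(f)^t\widehat{R^+}$. So the image of $\ell_\eta(h)$ in $H^n_{\mathfrak m}(B')$ is
$$\sum_j\sigma_j(h)\sigma_j(\eta)=0.$$
Finally, $B'$ is a complete big Cohen–Macaulay algebra over each regular ring $A_m$, hence faithfully flat over it. So $E_\infty\to H^n_{\mathfrak m}(B')$ is injective. ∎

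**Proof of Theorem A.** By Proposition 6.1, $\nu_f(\eta)=\nu(\ell_\eta)$. This is finite because a power of $f$ kills $\eta$. Apply Theorem 5.1. ∎

Proposition 6.1 also shows that (c) holds exactly when $t\ge\nu_f(\eta)$.

**Proof of Theorem B(2).** We may assume $D\ne0$. Choose $K_R\ge0$, and write $j(K_R+\Delta)=\operatorname{div}h$ and $jD=\operatorname{div}f$. By definition, $\tau_{\mathscr B}(R,\Delta+tD)$ is the annihilator in $\omega_R$ of
$$\{\eta\in H^n_{\mathfrak m}(R): h^{1/j}f^{t/j}\eta=0\text{ in }H^n_{\mathfrak m}(B)\text{ for some BCM algebra }B\}.$$
This set equals $\{\eta:\nu_f(h^{1/j}\eta)\le t/j\}$. Apply Theorem A to the complete local domain $R[h^{1/j}]\subset R^+$. ∎

**Proof of Theorem B(1).** We first show that for regular $R$,
$$f^{t'}\eta=0\ \text{ in }H^n_{\mathfrak m}(R^+)\qquad\text{whenever }t'>\nu_f(\eta). \tag{6.1}$$
Comparisons of this kind appear in [BJP, §2] and [Yam, §2]. We give a proof that covers ramified $R$.

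Write $R=C[[y_1,\dots,y_n]]/(p-\phi)$, with $\phi=y_1$ or $\phi\in(p,y)^2$. The $p$-completed union $R_\infty$ of the regular rings $W[[y^{1/p^m}]]/(p-\phi)$ is perfectoid [CS, Lemma 3.1.1]. Map it to $\widehat{R^+}$. As above, every BCM algebra is then faithfully flat over $R_\infty$ modulo powers of $p$.

Choose $t=b/q$ with $p\nmid q$ and $\nu_f(\eta)<t<t'$. Choose a BCM algebra $B$ in which $f^t\eta=0$. Put
$$Q=(R_\infty[z]/(z^q-f))_{\rm perfd},\qquad J=\ker\big(R_\infty\to(R_\infty/f)_{\rm perfd}\big).$$
The almost purity theorem [BS, Theorem 10.9] says that $Q\widehat\otimes^L_{R_\infty}Q\to\prod_{\mu_q}Q$ is a $J$-almost isomorphism. Base change along $Q\to B$, $z\mapsto f^{1/q}$. It follows that $J$ kills the kernel of
$$Q\otimes_{R_\infty}H^n_{\mathfrak m}(B)\to\prod_{\mu_q}H^n_{\mathfrak m}(B).$$

The element $z^b\otimes\eta$ is in this kernel. By faithful flatness, $Jz^b\eta=0$ in $H^n_{\mathfrak m}(Q)$. Now map $Q$ to $\widehat{R^+}$. The $p$-adic closure of $J\widehat{R^+}$ contains every $f^\epsilon$, so (6.1) follows.

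The kernel of $f^t:H^n_{\mathfrak m}(R)\to H^n_{\mathfrak m}(R^+)$ therefore lies between $\{\nu_f<t\}$ and $\{\nu_f\le t\}$. By Theorem A, this kernel is constant on each interval $(\frac iN,\frac{i+1}N)$. So is its annihilator $\tau_+(R,f^t)$. Finally, $\operatorname{ppt}(f)=\nu_f(\eta_0)$ for a socle generator $\eta_0$ of $H^n_{\mathfrak m}(R)$, and this number is rational. ∎

**Proof of Theorem B(3).** We use the following results of [BMP]. For a ℚ-Cartier divisor $G$ there is a coherent test module $\tau(\omega_X,G)$, and $\tau(X,\Delta)=\tau(\omega_X,K_X+\Delta)$. It commutes with smooth pullback. Its completion at a point of residue characteristic $p$ is the test module for a sufficiently large BCM algebra.

Let $V$ be the base DVR. By quasi-compactness we may assume that $X=\operatorname{Spec}V[b_1,\dots,b_m]$. We may also assume that $j(K_X+\Delta)=\operatorname{div}h$ and $jD=\operatorname{div}f$, with $h,f\in\mathcal O(X)$.

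Let $T$ be the normalization of the graded ring $V[z,zb_1,\dots,zb_m]$. Then $T[1/z]=\mathcal O(X)[z^{\pm1}]$, and every homogeneous prime of $T$ lies in one maximal ideal $\mathfrak n\ni p$. Choose $e\ge1$ with $z^eh,z^ef\in T$, and put
$$\tau_t=\tau\big(\omega_T,\tfrac1j\operatorname{div}(z^eh)+\tfrac tj\operatorname{div}(z^ef)\big).$$
The proof of (2), applied to the completion of $T_{\mathfrak n}$, gives an $N$ such that $(\tau_t)_{\mathfrak n}$ is constant on every interval $[\frac iN,\frac{i+1}N)$.

The same then holds at every homogeneous prime of $T$. These primes include the generic point of each fibre of $X\times\mathbb G_m\to X$. Smooth pullback and faithful flatness give the result at every point of $X$, with the same $N$. ∎
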